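# Stabilizing Majorana Fermions at Non-Zero Temperature with Nested Redundancy in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Distant Majorana fermions can share quantum information, but thermal excitations erase it. Arrays of interacting Kitaev chains have been proposed as a redundant encoding that survives at non-zero temperature. We show that the string order of these arrays vanishes in the thermodynamic limit, and that a nested form of redundancy succeeds in three dimensions. We construct short-range fermion Hamiltonians on a cube of side $L$ with $L/2^{O(\log^*L)}$ Majorana zero modes, where $\log^*$ is the iterated logarithm. Below a size-independent temperature their joint state survives for a time $\exp[\beta L/2^{O(\log^*L)}]$, even if the bath injects single fermions anywhere. The construction also gives a qubit memory that improves the best known three-dimensional lifetime, $\exp[\Omega(L/\log^{1+\epsilon}L)]$.

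---

*Introduction:* The ends of a Kitaev chain host Majorana fermions (MFs) that together define one non-local fermion [1]. Thermal quasiparticles can travel between the ends, and the environment can inject fermions directly. Both processes limit the lifetime of the non-local state, however long the chain is.

Lin and Scarola proposed redundancy as a remedy [2]. They coupled parallel chains by dipolar repulsion and inferred a non-zero ordering temperature for the chain parities from simulations of finite lattices. But string operators in low dimensions are thermally fragile [3]. Planar Majorana codes can encode an MF in many physical modes [4,5], yet their energy barriers stay bounded [4].

Passive storage of qubits has advanced further. It has long been known in four dimensions [6]. In three dimensions, layer codes have large energy barriers but self-correct only partially [7,8]. Balasubramanian, Davydova, and Lin obtained the first three-dimensional self-correcting memory [9]. Yuan then stored $\Omega(L/\log^{2+\epsilon}L)$ qubits for a time $\tau$ with $\log\tau=\Omega(L/\log^{1+\epsilon}L)$, and showed that local stabilizer memories obey $\log\tau=O(L)$ [10]. These results do not supply an MF. The standard encoding of qubits in fermions yields only even logical operators [4], whereas an MF must be odd to anticommute with a distant partner.

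We construct what are, to our knowledge, the first thermally stable MFs in three dimensions. We also reduce the polylogarithmic losses in lifetime and capacity to $2^{O(\log^*L)}$, which grows more slowly than any fixed iterate of the logarithm. We take from Refs. [9,10] the strategy of a tower of codes whose excitations become rarer at each scale. The new ingredients are a layer construction for odd logical operators and a level map that gains an arbitrarily large factor in energy while wasting only a constant factor in length.

*Limits of Coupled Chains:* At half filling the $L\times L$ model of Ref. [2] has hopping and pairing $g>0$ along rows and density repulsion $V$ between rows. Let $P_j$ be the fermion parity of row $j$. We prove in Sec. A of the Supplementary Material that
$$|\langle P_jP_{j'}\rangle|\le\tanh^L(\beta V/2),\qquad j\ne j'. \tag{1}$$
The order parameter $L^{-2}\sum_{j,j'}\langle P_jP_{j'}\rangle$ of Ref. [2] therefore tends to zero at every non-zero temperature. The string order seen there is a finite-size effect, and a different mechanism is needed.

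*Model:* We place a bounded number of Majorana modes on each site of a cubic lattice. For a binary vector $e$, let $c[e]$ be the Hermitian product of the modes it selects. We consider
$$H=-\sum_x S_x . \tag{2}$$
The *checks* $S_x=\pm c[s_x]$ are commuting even products with a common $+1$ eigenstate. Their range and their number per site are bounded by absolute constants. A *syndrome* $\sigma$ is a pattern of violated checks, with projector $\Pi_\sigma$ and Gibbs probability $p_\beta(\sigma)\propto e^{-2\beta|\sigma|}$.

The bath may couple to every product $c[e]$, even or odd, whose diameter is at most a fixed $r$. We use the Davies master equation. Its jump operators are $c[e]\Pi_{e,\omega}$, where $\Pi_{e,\omega}$ projects onto syndromes whose energy $c[e]$ raises by $\omega$. The rates obey $W_e(\omega)=e^{-\beta\omega}W_e(-\omega)\le1$.

We use the standard thermal encoding [6,9–11]. A decoder assigns to each syndrome an error $e_\sigma$ that produces it, with $e_0=0$. A ground state $\rho_0$, possibly entangled with outside fermions, is stored as
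$$\rho(0)=\sum_\sigma p_\beta(\sigma)\,c[e_\sigma]\,\rho_0\,c[e_\sigma]. \tag{3}$$

**Theorem.** *There are constants $a,\beta_0>0$ with the following property. Put $\Lambda=L\,2^{-a\log^*L}$. For all sufficiently large $L$ and every odd $K\le\Lambda$, there are a Hamiltonian (2) in a cube of side $L$ and a decoder such that:*

*(i) The logical operators are generated by $K$ odd Hermitian operators with $\{\gamma_i,\gamma_j\}=2\delta_{ij}$ and $[H,\gamma_i]=0$. Even products of these and of outside modes have the same expectation values in $\rho(0)$ as in $\rho_0$.*

*(ii) For all $\beta\ge\beta_0$, all $\rho_0$, and all $t\ge0$,*
$$\tfrac12\|\rho(t)-\rho(0)\|_1\le t\,e^{-\beta\Lambda}. \tag{4}$$

For $K=1$ the cube holds one unpaired MF. Two such cubes, at any separation, retain the occupation $i\gamma\gamma'$ of their shared fermion for a time of order $e^{\beta\Lambda}$. This is the long-distance, long-time correlation sought in Ref. [2].

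*Codes with a Mirror:* We work over $\mathbb F_2$ and measure distance on $\mathbb Z^3$ in the maximum norm. Write $\bar y=(y_3,y_2,y_1)$ for the mirror image of a site $y$. A *code* is a complex
$$C_1\xrightarrow{\partial}C_0\xrightarrow{\partial}C_{-1},\qquad C_i=\bigoplus_yC_i^y,\qquad\partial^2=0,$$
whose terms hold checks, errors, and syndromes. It carries a nondegenerate symmetric form $\langle\cdot,\cdot\rangle$ that pairs $C_i^y$ only with $C_{-i}^{\bar y}$ and makes $\partial$ self-adjoint. Its *width* is an upper bound on all $\dim C_i^y$. Its *range* bounds the distance over which $\partial$ acts. Its logical space is $\mathcal H(C)=\ker\partial/\operatorname{im}\partial$ in degree zero.

We use Albert's theorem [12]: a nondegenerate symmetric binary form has an orthonormal basis if $\langle e,e\rangle=1$ for some $e$. This condition always holds in odd dimension.

A code of range 1 and bounded width gives a Hamiltonian (2) as follows. To each space $C_0^y+C_0^{\bar y}$, adjoin two orthonormal vectors, with their sum as an extra check. The enlarged space has an orthonormal basis, which we take as physical Majorana modes. Place them at whichever of $y,\bar y$ has $y_1\ge y_3$. This folding does not increase distances. The form now measures overlap parity, and $\langle\partial x,\partial x'\rangle=0$. The products $c[\partial x]$, with $x$ running over bases of the $C_1^y$, are therefore even and commute. We choose all signs to match one joint eigenstate. The extra pairs carry no logical modes, and the decoder discards their components.

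*Mechanism of Nested Redundancy:* We start with many modes on one site and repeatedly trade width for length. Each step has four parts:

1. Attach cat states that flag partially applied checks, in the manner of Shor [13].
2. Encode all modes of a site together in a quantum Reed–Solomon code [14].
3. Replace the checks by a highly redundant list of random products.
4. Spread the result over intersecting layers [7], preserving the mirror. Folding a code across a mirror is familiar from surface and color codes [15].

Random dense checks were used in layer codes by Gu *et al.*, whose barrier bound loses a logarithm [8]. We avoid that loss by using large symbols, as in classical concatenation [16]. The next step then encodes whole symbols at once. A single factor of length thus provides both room for the symbols and enough energy to overcome their positional entropy. Sections B–F prove the precise statement.

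**Proposition.** *There are absolute integers $\Gamma$ and $k_*$ with the following property. Let $C$ be a code of range 1 and width $k\ge k_*$ in the box $|y|\le A$. Let $m$ be the least odd integer with $m\ge(\log_2k)^2$. Then there are an integer $\lambda\in[k/m,\Gamma k/m]$, a code $C'$ of range 1 and width $\Gamma m$ in the box $|Y|\le\lambda(A+5)$, and a map $\Phi:C_0'\to C_0$, such that:*

*(a) $\Phi(e)=Fe+\phi(\partial e)$ with $\phi(0)=0$, where $F$ is linear and induces an isomorphism $\mathcal H(C')\to\mathcal H(C)$.*

*(b) If $e+e'$ is supported within distance $d$ of a point $Y$, then $\Phi(e)+\Phi(e')$ is supported within distance $d/\lambda+\Gamma$ of $Y/\lambda$.*

*(c) Call $y$ heavy for $e$ if $\partial e$ is non-zero on at least $\lambda/\Gamma$ sites within distance $\Gamma\lambda$ of $\lambda y$. Then $\partial\Phi(e)$ is supported on heavy sites.*

*(d) If $A=0$, the origin is not heavy for $e$, and $e+e'$ occupies at most $\lambda/\Gamma$ sites, then $\Phi(e)+\Phi(e')\in\partial C_1$.*

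*Thermal Stability of the Zero Modes:* We now derive the Theorem. Let $C^{(0)}$ consist of $K\le k_0$ orthonormal modes at the origin, with no checks. Apply the Proposition repeatedly to obtain codes $C^{(i)}$ of widths $k_i$, with scale factor $\lambda_i$ from level $i$ to level $i+1$. Stop at the first $\ell$ with $k_\ell<k_*$. The code $C^{(\ell)}$ defines $H$.

Set $\theta=[2\Gamma(2\Gamma+1)^3]^{-1}$. Enlarge $k_*$ so that $k_{i+1}\le\min\{\theta^2k_i,(\log_2k_i)^3\}$ for $i<\ell$. Then
$$\ell=O(\log^*k_0),\qquad 2\le \frac{k_i}{k_{i+1}}\le\lambda_i\le\Gamma^2\frac{k_i}{k_{i+1}} . \tag{5}$$
The final box has radius at most $10\prod_i\lambda_i\le10\,\Gamma^{2\ell}k_0$.

Let $\Theta$ be the composite of the maps $\Phi$, from physical errors to $\mathbb F_2^K$. By (a), adding an error with zero syndrome shifts $\Theta$ by its logical class. Each syndrome thus has an error $e_\sigma$ with $\Theta(e_\sigma)=0$, unique up to checks. This is our decoder.

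The logical space has odd dimension $K$. Its form is nondegenerate because $\ker\partial=(\operatorname{im}\partial)^\perp$. It therefore has an orthonormal basis $l_1,\dots,l_K$. These vectors have odd weights and even mutual overlaps. Since $c[l_i]c[e]=(-1)^{|e|+\langle l_i,e\rangle}c[e]c[l_i]$, the operators
$$\gamma_i=c[l_i]\sum_\sigma(-1)^{\langle l_i,e_\sigma\rangle}\Pi_\sigma$$
satisfy (i).

To prove (ii), we first recall that any $s$ specified checks are all violated with probability at most $e^{-2\beta s}$ (see also Ref. [10]). Such syndromes, if any exist, restrict on the remaining checks to a coset of the group of syndromes that violate none of the $s$. The function $e^{-2\beta|\sigma|}$ has non-negative Fourier coefficients. Its sum over the coset is therefore at most its sum over the group, which is at most its sum over all syndromes.

Call a random set *$b$-sparse* if it contains any $s$ given sites with probability at most $e^{-bs}$. By (a), the physical syndrome determines a syndrome at every level. At level $\ell$ its support is $b_\ell$-sparse with $b_\ell=\beta$, provided $\beta\ge\ln k_*$.

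Suppose that the support at level $i+1$ is $b_{i+1}$-sparse and that
$$b_{i+1}\ge6\ln(2\Gamma\lambda_i+1). \tag{6}$$
Among any $s$ sites of level $i$, some $s'\ge s/(2\Gamma+1)^3$ are congruent modulo $2\Gamma+1$. Their cubes in (c) are disjoint. They are all heavy with probability at most
$$\left[(2\Gamma\lambda_i+1)^3e^{-b_{i+1}}\right]^{\lceil\lambda_i/\Gamma\rceil s'}\le e^{-\theta\lambda_ib_{i+1}s}.$$
The heavy sites, and hence the syndrome at level $i$, are thus $b_i$-sparse with $b_i=\theta\lambda_ib_{i+1}$.

This recursion gives $b_i/b_{i+1}\ge(k_i/k_{i+1})^{1/2}$, so
$$b_{i+1}\ge\beta\sqrt{k_{i+1}/k_*}\ge\beta\,k_*^{-1/2}\log_2k_i .$$
The right side of Eq. (6) is $O(\log k_i)$. One absolute $\beta_0$ therefore ensures Eq. (6) at every level. The origin of level 0 is heavy with probability at most $e^{-b_0}$, where
$$b_0\ge\beta\,\theta^\ell k_0/k_* . \tag{7}$$

On the state (3), the master equation acts as a classical Markov chain on errors with stationary syndrome distribution. One jump changes the unfolded error in at most two balls of radius $r$. Apply (b) to one ball at a time. At every level the change lies in two balls of radius $r+2\Gamma$. For large $k_0$ it therefore occupies at most $\lambda_0/\Gamma$ sites at level 1. The seed has no checks, so (d) shows that the jump preserves $\Theta$ unless the origin is heavy.

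The total jump rate is $O(L^3)$. Hence $\Theta$ changes before time $t$ with probability at most $O(L^3)\,t\,e^{-b_0}$. On every other trajectory the final state is $c[e_\sigma]\rho_0c[e_\sigma]$, where $\sigma$ is the final syndrome. Since $\sigma$ has distribution $p_\beta$, this probability bounds the trace distance in Eq. (4).

Finally, take $k_0=\lfloor L\,2^{-a_1\log^*L}\rfloor$, with $a_1$ large enough that the code fits in the cube. Equations (5) and (7) give Eq. (4) for a sufficiently large $a>a_1$. ∎

*Consequence for Qubits:* Replace each mode by a qubit, and each check by an $X$-type and a $Z$-type copy [4]. The result is a local Calderbank–Shor–Steane code with $K$ logical qubits. Its two syndromes each have distribution $p_\beta$, and the argument above applies to each. For a bath with local Pauli couplings, Eq. (4) holds with an extra factor of 2. Thus $L/2^{O(\log^*L)}$ qubits can be stored with
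$$\log\tau\ge\beta L/2^{O(\log^*L)}.$$
This improves both three-dimensional bounds quoted from Ref. [10]. At fixed temperature, $\log\tau$ is within a factor $2^{O(\log^*L)}$ of the upper limit.

*Conclusion:* Repulsion between parallel chains does not produce string order at non-zero temperature. Redundancy at a few widely separated scales does stabilize MFs in three dimensions, without any assumption of parity conservation.

Our result is an existence theorem. The interactions are many-body and not translation invariant, the constants are large, and we do not propose a dipolar realization. We have not treated static perturbations or the preparation of the state (3). Unlike Ref. [10], we give neither explicit checks nor an efficient decoder. Whether $\log\tau=\Theta(L)$ is attainable remains open.

## Supplementary Material

### A. String Order in Coupled Chains

In this section we prove Eq. (1). The Jordan–Wigner transformation maps the model of Ref. [2] to
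$$-g\sum_{i,j}X_{i,j}X_{i+1,j}+\frac V4\sum_{i,j}Z_{i,j}Z_{i,j+1},\qquad P_j=\prod_iZ_{i,j},$$
with $j$ periodic. Expand the Gibbs trace in $g$ in the $Z$ basis. All weights are non-negative.

Condition on the bonds and imaginary times of all $XX$ insertions. Each spin history is then $z_{i,j}\,\epsilon_{i,j}(\tau)$, with a fixed sign function $\epsilon_{i,j}$ and a free initial spin $z_{i,j}$. The initial spins form independent Ising rings, one for each column, with couplings
$$J_{i,j}=-\frac V4\int_0^\beta\epsilon_{i,j}\,\epsilon_{i,j+1}\,d\tau,\qquad|J_{i,j}|\le\beta V/4 .$$
On a ring, $\langle z_jz_{j'}\rangle=(t_1+t_2)/(1+t_1t_2)$, where $t_1,t_2$ are the products of $\tanh J$ along the two arcs. Both have modulus at most $\tanh(\beta V/4)$, so the correlation has modulus at most $\tanh(\beta V/2)$. Multiplying over the $L$ columns and averaging over insertions gives Eq. (1). ∎

### B. Flags and Inner Code

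We now begin the proof of the Proposition. Throughout, $k$ is large and implicit constants are absolute. Let $N_d(y)$ be the set of sites of the box within distance $d$ of $y$.

**Flags.** For every $y$ and every $y'\in N_1(y)$, add a *leg* $X^{y,y'}=\mathbb F_2^k$ at $y'$ and its dual $Z^{y,y'}$ at $\bar y'$. The form pairs these two spaces only with each other. The flag of $y$ has two kinds of stabilizer:

- A *label vector* has the same value on all legs $X^{y,y'}$.
- A *comparison vector* has the same value on $Z^{y,y}$ and on one other $Z^{y,y'}$.

These vectors are mutually orthogonal and span half of the added space, so flags add no logical modes. Let $\tilde C^y$ be $C_0^y$ together with the spaces added at $y$. Its dimension is at most $55k$.

**Inner code.** Let $n$ be the least odd multiple of 3 with $nm>165k$, and put $\lambda=300n$. Then $\lambda=\Theta(k/m)$ and $\lambda\le2^m$.

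Let $\mathbb F=\mathbb F_{2^m}$, and give $\mathbb F^n$ the binary form $\operatorname{Tr}\sum_iv_iv_i'$. Choose distinct $\alpha_i\in\mathbb F$, and define $\nu_i$ by $\nu_i^{-2}=\prod_{j\ne i}(\alpha_i-\alpha_j)$. The generalized Reed–Solomon code and its dual are
$$R=\{(\nu_iQ(\alpha_i))_i:\deg Q<n/3\},\qquad R^\perp=\{(\nu_iQ(\alpha_i))_i:\deg Q<2n/3\}.$$
The quotient $R^\perp/R$ has odd binary dimension $nm/3>55k$.

Place a copy of $\mathbb F^n$ at each site, pairing the copies at $y$ and $\bar y$. Embed the spaces $\tilde C^y$ in the local quotients $R^\perp/R$, preserving the form. Freeze the unused modes by enlarging $R$ to a space $R^y$. There are two cases:

- If $y\ne\bar y$, embed using dual bases at the two sites. Add the unused basis vectors to $R$ at one of the two sites.
- If $y=\bar y$, Albert's theorem identifies $R^\perp/R$ with $\tilde C^y$ plus some orthonormal vectors. Pair these vectors and add the sum of each pair to $R$. If one is left over, pair it with one extra mode appended to the first coordinate.

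Call the resulting site space $D_0^y$. It has $n$ ordered *blocks*, one per coordinate, of dimension at most $m+1$. Lift the embedding to a linear map $E:\tilde C^y\to R^\perp$. The orthogonal complement of $R^{\bar y}$ in $D_0^y$ is
$$U^y=R^y\oplus E\tilde C^y .$$
The $\mathbb F^n$ part of a non-zero element of $U^y$ is a non-zero element of $R^\perp$. It therefore occupies more than $n/3$ blocks.

The adjoint $\pi=E^\dagger$ acts within each site and satisfies $\pi E=1$ and $\pi R^y=0$. Write $\pi_C$ and $\pi_{y,y'}$ for its components in $C_0$ and $X^{y,y'}$.

**Local stabilizer spaces.** Let $S^y$ be the span of:

- $E\partial C_1^y$;
- the encoded label vectors of the flag of $y$;
- all encoded comparison vectors supported in $N_2(y)$;
- all $R^{y'}$ with $y'\in N_2(y)$.

The space $S^y$ is supported in $N_2(y)$. The sum $\mathcal S=\sum_yS^y$ is self-orthogonal, and $\pi_C$ induces $\mathcal S^\perp/\mathcal S\cong\mathcal H(C)$.

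Every $s\in S^y$ has $\pi_Cs\in\partial C_1^y$. It takes one value, its *label*, on all legs $X^{y,y'}$, and it vanishes on the $X$ legs of other flags.

### C. Redundant Checks

Here we choose the checks of an intermediate code $D$. Let $D_1^y$ consist of $\lambda$ ordered blocks $\mathbb F_2^m$. Let $\partial$ send each basis vector to an independent uniform element of $S^y$. Define $D_{-1}^{\bar y}$ as the dual of $D_1^y$, block by block, and define $\partial$ on $D_0$ by adjointness. Then $D$ has range 2, and $(\partial e)^y$ lists $\langle e,s\rangle$ for $\lambda m$ random elements $s\in S^{\bar y}$.

A *tail* of a vector at one site is obtained by deleting all blocks before some threshold. A *word* at $y$ is either a vector in one block of $D_0^y$, or a tail of $(\partial w)^y$ with $w$ in one block of $D_1$. A *term* at $y$ is either a vector in one block of $D_{-1}^y$, or a tail of $(\partial v)^y$ with $v$ a word. Section E will show that elementary errors in the layers become words, and elementary excitations become terms.

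**Lemma 1.** *There is an absolute $\kappa>0$ such that, with $u=\lfloor\kappa n\rfloor$, some choice of checks has the following properties at every site $y$.*

*(G1) If $(\partial e)^y$ is a sum of $u'\le u$ terms, then some sum $v$ of at most $u'$ words satisfies $\langle e,s\rangle=\langle v,s\rangle$ for all $s\in S^{\bar y}$.*

*(G2) If a sum of at most $2u$ words at $y$ lies in $U^y$, it equals $(\partial w)^y$ for some $w\in D_1$ occupying at most $2u$ blocks.*

*(G3) If $w\in D_1^y$ is non-zero and occupies at most $8u$ blocks, then $\partial w$ has non-zero label.*

*Proof.* A word or term at $y$ is described by a bounded number of nearby sites, block numbers, thresholds, and block vectors. This takes $O(m)$ bits and does not refer to the random checks. Lists of at most $8u$ such items have $2^{O(um)}$ descriptions. We bound the failure probability for a fixed description.

(G1) Fix also the functional $\psi=\langle e,\cdot\rangle$ on $S^{\bar y}$. There are at most $2^{125(nm+1)}\le2^{250nm}$ choices. Each term singles out at most one block of $D_1^{\bar y}$: the dual of its own block, or the block that defines its word. Reveal the checks in these blocks and all checks at other sites. This determines the words $v_i$ in the description.

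Suppose that $\psi$ differs from $\langle v,\cdot\rangle$ for every subset sum $v$ of the $v_i$. Each unrevealed check $s$ must satisfy $\psi(s)=\langle v,s\rangle$ for a subset sum $v$ fixed by its block number. These events are independent and have probability $1/2$. There are at least $(\lambda-u)m$ of them. The total failure probability is thus at most $2^{-50nm+O(um)}$.

(G2) Apart from at most $2u$ single-block words, the sum equals $\partial w_i$ on block $i$. Here $w_i\in D_1$ is fixed by the description, is supported in $N_2(y)$, and occupies at most $2u$ blocks.

Suppose first that one value $w$ occurs for more than $3n/4$ indices $i$. If the sum lies in $U^y$, so does its difference from $(\partial w)^y$. That difference occupies at most $n/4+2u\le n/3$ blocks, so it vanishes, as required.

Otherwise at least $n^2/4$ ordered pairs $(i,j)$ have $w_i\ne w_j$. A random linear functional separates each such pair with probability $1/2$. Some functional $\chi$ therefore gives a set $J=\{i:\chi(w_i)=1\}$ with $|J|(n-|J|)\ge n^2/16$. Both $J$ and its complement have at least $n/16$ elements.

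Take $\zeta$ in the copy of $R$ at $y$. It belongs to $S^{y'}$ for every $y'\in N_2(y)$. Replacing $\partial w$ by $\partial w+\chi(w)\zeta$ at these sites thus preserves the distribution of the checks. It changes our sum by the restriction $\zeta|_J$.

We bound the $\mathbb F$-rank of $\zeta\mapsto\zeta|_J$ modulo $R^\perp$. Since $R\subset R^\perp$, complementing $J$ does not change this map, and we may assume $|J|\le n/2$. The restrictions form a space of dimension $\min(|J|,n/3)$. The elements of $R^\perp$ supported on $J$ form a space of dimension $\max(0,|J|-n/3)$. The rank is at least the difference, which is at least $n/16$. Averaging over $\zeta$ shows that the sum lies in $U^y$ with probability at most $2^{-nm/16}$.

(G3) For fixed $w\ne0$ the label is uniform. It vanishes with probability $2^{-k}\le2^{-nm/166}$.

For small $\kappa$, each site therefore fails with probability $2^{-\Omega(k)}$. Its failure event depends only on checks within distance 4 of $y$ or $\bar y$, so it is independent of all but $d=O(1)$ other such events. The Lovász local lemma [17] guarantees that all events can be avoided when each has probability at most $1/(4d)$. This holds for large $k$, whatever the size of the box. ∎

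We fix such a choice. Property (G1) with $u'=0$ shows that the checks at $y$ span $S^y$. Hence $\pi_C$ induces $\mathcal H(D)\cong\mathcal H(C)$.

### D. Local Decoder

We next define $\Psi:D_0\to C_0$ in two stages, breaking all ties by a fixed rule.

First, at each site choose $\hat v^y\in e^y+U^y$ that is a sum of the fewest words at $y$. Put $\tilde e=e+\sum_y\hat v^y$.

Second, for each $y$ and $y'\in N_1(y)$, choose $\hat w^{y,y'}\in D_1^y$ with the fewest occupied blocks such that $\partial\hat w^{y,y'}$ has label $\pi_{y,y'}\tilde e+\pi_{y,y}\tilde e$. Such a vector exists because the checks span $S^y$. Set
$$\Psi(e)=\pi_C\tilde e+\sum_y\sum_{y'\in N_1(y)}\left(\pi_C\,\partial\hat w^{y,y'}\right)^{y'}. \tag{8}$$

**Lemma 2.**

1. *$\Psi(e)+\pi_Ce$ depends only on $\partial e$, and $\Psi(0)=0$.*
2. *$\Psi(e)^y$ depends only on $e$ in $N_1(y)$.*
3. *$(\partial\Psi(e))^y$ depends only on $(\partial e)^y$.*
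4. *If $v$ is a sum of at most $u$ words, then $\Psi(v)\in\partial C_1$.*

*Proof.* The first stage uses only pairings of $e$ with the spaces $R^{\bar y}$. The second also uses pairings with encoded comparison vectors. This proves statement 1, and statement 2 follows from Eq. (8).

The quantity in statement 3 is determined by three pieces of data. These are $(\partial\pi_Ce)^y$, the $\hat v^{y'}$ with $y'\in N_2(y)$, and the leg differences with both legs in $N_2(y)$. All are fixed by the pairings of $e$ with $S^{\bar y}$, and hence by $(\partial e)^y$.

For statement 4, take $e=v$. By minimality, $\tilde e^{y'}\in U^{y'}$ is a sum of at most $2u$ words. By (G2),
$$\tilde e^{y'}=\sum_y(\partial w^{y,y'})^{y'},$$
where each $w^{y,y'}\in D_1^y$ occupies at most $2u$ blocks. Thus $\pi_{y,y'}\tilde e$ is the label of $\partial w^{y,y'}$. The vector $w^{y,y'}+w^{y,y}$ is a candidate for $\hat w^{y,y'}$ and occupies at most $4u$ blocks. Minimality and (G3) force the two to be equal. Equation (8) becomes
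$$\Psi(v)=\sum_y\pi_C\,\partial w^{y,y}\in\partial C_1 .\qquad∎$$

### E. Layers with a Mirror

In this section we reduce the width of $D$. We adapt layer codes [7] and analyze them by homological perturbation, as Refs. [9,10] do for their level maps.

**Lemma 3.** *There are a code $C'$ of range 1 and width $O(m)$ in the box $|Y|\le\lambda(A+5)$, and a chain map $f:C'\to D$ inducing an isomorphism on homology, with the following properties. If $b$ is supported at one site $Y$, then $fb$ is supported within distance $O(1)$ of $Y/\lambda$. In degree $0$, $fb$ is a sum of $O(1)$ words. In degree $-1$, it is a sum of $O(1)$ terms.*

*Proof.* **Layers.** For an integer interval $I$, let $P(I)$ be the chain complex of the path, with edges in degree 1 and vertices in degree 0. Let $P^*(I)$ be its transpose, with edges in degree $-1$. Inserting the vertex $h$ and reading its coefficient define chain maps $\mathrm{in}_h:\mathbb F_2\to P$ and $\mathrm{ev}_h:P^*\to\mathbb F_2$. For an edge $\varepsilon$, write $h>\varepsilon$ if $h$ is at least its upper endpoint.

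Denote blocks of $D_1,D_0,D_{-1}$ by $x,q,z$, and the components of $\partial$ by $\partial_{qx},\partial_{zq}$. For block number $i\in\{0,\dots,\lambda-1\}$ at site $y$, set
$$\xi(x)=\lambda y_1+i,\qquad\xi(q)=\lambda y_2+i,\qquad\xi(z)=\lambda y_3+i .$$
In direction $d$, give $q$ the interval $I_d=[\lambda(y_d-2),\lambda(y_d+3)]$. Give $x$ and $z$ the interval $I_d=[\lambda(y_d-4),\lambda(y_d+5)]$. Define
$$\begin{aligned}
\mathsf L_x&=x\otimes P^*(I_2)\otimes P^*(I_3)&&\text{in the plane }Y_1=\xi(x),\\
\mathsf L_q&=q\otimes P(I_1)\otimes P^*(I_3)&&\text{in the plane }Y_2=\xi(q),\\
\mathsf L_z&=z\otimes P(I_1)\otimes P(I_2)&&\text{in the plane }Y_3=\xi(z).
\end{aligned}$$
Each layer has degrees $1,0,-1$. Each cell is placed at its lowest corner.

Since $D$ has range 2, the intervals of $q$ lie inside those of every adjacent $x$ or $z$, and their planes meet $\mathsf L_q$. With $\mathrm{res}$ and $\mathrm{inc}$ denoting restriction and inclusion of intervals, we have chain maps
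$$\begin{aligned}
\mathsf L_x\to\mathsf L_q&:\quad\partial_{qx}\otimes\mathrm{in}_{\xi(x)}\otimes\mathrm{ev}_{\xi(q)}\otimes\mathrm{res},\\
\mathsf L_q\to\mathsf L_z&:\quad\partial_{zq}\otimes\mathrm{inc}\otimes\mathrm{in}_{\xi(q)}\otimes\mathrm{ev}_{\xi(z)} .
\end{aligned}\tag{9}$$
The last three factors refer to directions 1, 2, 3. The composite, summed over $q$, is
$$\sum_q\partial_{zq}\partial_{qx}\otimes\mathrm{in}_{\xi(x)}\otimes\mathrm{in}_{\xi(q)}\mathrm{ev}_{\xi(q)}\otimes\mathrm{ev}_{\xi(z)} . \tag{10}$$

**Dimers.** We must cancel Eq. (10) without breaking the mirror. We do so by inserting Majorana dimers along the lines where $\mathsf L_x$ meets $\mathsf L_z$.

Let $G$ be the exact complex with basis $d_+;\mu,\mu';d_-$ in degrees $1;0;-1$, where $\partial d_+=\mu+\mu'$ and $\partial\mu=\partial\mu'=d_-$. Its form makes $\mu,\mu'$ orthonormal and pairs $d_+$ with $d_-$. For $\varepsilon=[h,h+1]$ define
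$$\begin{aligned}
g_\varepsilon:P^*\to G,&\qquad h\mapsto\mu,\quad h+1\mapsto\mu',\quad\varepsilon\mapsto d_-,\\
g_\varepsilon^\dagger:G\to P,&\qquad\mu\mapsto h,\quad\mu'\mapsto h+1,\quad d_+\mapsto\varepsilon,
\end{aligned}$$
with all other basis vectors sent to zero. These are mutually adjoint chain maps, and
$$g_\varepsilon^\dagger g_\varepsilon=\mathrm{in}_h\mathrm{ev}_h+\mathrm{in}_{h+1}\mathrm{ev}_{h+1}.$$

Put $M_{zx\varepsilon}=\sum_{\xi(q)>\varepsilon}\partial_{zq}\partial_{qx}$. Because $\partial^2=0$ in $D$, this map vanishes unless $\varepsilon$ lies between the planes of two blocks $q$ adjacent to both $x$ and $z$. When it is non-zero, place $\mathsf G_{zx\varepsilon}=\operatorname{im}M_{zx\varepsilon}\otimes G$ at $(\xi(x),h,\xi(z))$, with maps
$$\mathsf L_x\to\mathsf G_{zx\varepsilon}:\ M_{zx\varepsilon}\otimes g_\varepsilon\otimes\mathrm{ev}_{\xi(z)},\qquad
\mathsf G_{zx\varepsilon}\to\mathsf L_z:\ 1\otimes\mathrm{in}_{\xi(x)}\otimes g_\varepsilon^\dagger . \tag{11}$$
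In their composite, summed over $\varepsilon$, the coefficient of $\mathrm{in}_h\mathrm{ev}_h$ is
$$M_{zx[h-1,h]}+M_{zx[h,h+1]}=\sum_{\xi(q)=h}\partial_{zq}\partial_{qx}.$$
This cancels Eq. (10).

Let $C'$ be the direct sum of all layers and dimers. Let $\partial_0$ be their internal differential, and let $\delta$ be the sum of the maps (9) and (11). We have shown that $(\partial_0+\delta)^2=0$.

**Form and locality.** The form on $D$ pairs each block with a mirror block, which we mark by a bar. Exchanging directions 1 and 3 pairs the corresponding layers cell by cell. It makes the two maps in Eq. (9) adjoint.

For $M=M_{zx\varepsilon}$ we have $M^\dagger=M_{\bar x\bar z\varepsilon}$. Pair their images by
$$(Mw,M^\dagger w')\mapsto\langle Mw,w'\rangle=\langle w,M^\dagger w'\rangle .$$
This pairing is well defined, symmetric, and nondegenerate, including when $z=\bar x$. Together with the form on $G$, it makes the two maps in Eq. (11) adjoint. Thus $C'$ is a code of range 1 in the stated box.

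Only $O(1)$ layers pass through a site, since the site fixes their block numbers and fixes their coarse sites up to $O(1)$ choices. It follows that only $O(1)$ dimers sit there. The width is $O(m)$.

**The map $f$.** We contract $(C',\partial_0)$ onto $(D,0)$ with maps $p,\iota,\eta$ satisfying $p\iota=1$ and $1+\iota p=\partial_0\eta+\eta\partial_0$:

- On $P$, the map $p$ sums the vertex coefficients, $\iota$ inserts the lowest vertex, and $\eta(h)$ is the path from that vertex to $h$.
- On $P^*$, the map $p$ reads the lowest vertex, $\iota$ gives the sum of all vertices, and $\eta(\varepsilon)=\sum_{h>\varepsilon}h$.
- On a layer, use $p\otimes p$, $\iota\otimes\iota$, and $\eta\otimes1+\iota p\otimes\eta$.
- On $G$, take $p=\iota=0$, $\eta(d_-)=\mu'$, $\eta(\mu)=d_+$, and $\eta(\mu')=0$.

These maps also satisfy $p\eta=0$, $\eta\iota=0$, and $\eta^2=0$. The perturbation lemma [18] states that, if $\delta\eta$ is nilpotent, then $f=p\sum_{j\ge0}(\delta\eta)^j$ is a homotopy equivalence from $(C',\partial_0+\delta)$ to $(D,f\delta\iota)$.

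Here $(\delta\eta)^3=0$. Equation (9) shows that $p\delta\iota$ is the original differential of $D$. The remaining contribution $p\delta\eta\delta\iota$ could only map $D_1$ to $D_{-1}$, so it vanishes by degree. Thus $f$ is a homotopy equivalence to the code $D$.

It remains to evaluate $f$ on a cell carrying a block vector. In degree 0:

- A cell of $\mathsf L_z$ or of a dimer gives zero.
- A cell of $\mathsf L_q$ gives a vector in $q$.
- For a cell of $\mathsf L_x$ carrying $w$, the map $\eta$ gives $w$ on a product of vertex sets $B_2\times B_3$, with $B_2$ a final segment. The image is $\sum\partial_{qx}w$ over those $q$ with $\xi(q)\in B_2$ and $\min I_3(q)\in B_3$. The second condition depends only on the site of $q$, so we obtain at most one word per site.

In degree $-1$:

- A cell of $\mathsf L_z$ or of a dimer gives a vector in $z$.
- The cell $(h,\varepsilon_3)$ of $\mathsf L_q$ carrying $v$ gives $\sum_{\xi(z)>\varepsilon_3}\partial_{zq}v$. At each site this is a tail of $\partial v$.
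- The cell $(\varepsilon_2,\varepsilon_3)$ of $\mathsf L_x$ carrying $w$ gives the same tail of $\partial v$, now with $v=\sum\partial_{qx}w$ over those $q$ with $\xi(q)>\varepsilon_2$ and $\varepsilon_3\subset I_3(q)$. This $v$ is a sum of $O(1)$ words.

Every block involved lies within $O(1)$ of $Y/\lambda$, and each site carries $O(1)$ cells. ∎

### F. Completing One Level

We finish the proof of the Proposition by setting $\Phi=\Psi\circ f$ and $F=\pi_Cf$. Properties (a) and (b) follow from Lemma 3, the isomorphism $\mathcal H(D)\cong\mathcal H(C)$, and statements 1 and 2 of Lemma 2.

For (c), recall that $u=\Theta(\lambda)$. If $\Gamma$ is large and $y$ is not heavy, Lemma 3 expresses $(\partial fe)^y=(f\partial e)^y$ as a sum of at most $u/2$ terms. By (G1) it equals $(\partial v)^y$, where $v$ is a sum of at most $u/2$ words. Statements 3 and 4 of Lemma 2 give
$$(\partial\Phi(e))^y=(\partial\Psi(v))^y=0 .$$

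For (d), the code $D$ has only one site, so $\partial fe=\partial v$ with the same $v$. Put $v'=v+f(e+e')$. For large $\Gamma$ this is a sum of at most $u$ words, and $\partial fe'=\partial v'$. Statement 1 of Lemma 2 gives
$$\Psi(fe)+\Psi(v)=\pi_C(fe+v)=\pi_C(fe'+v')=\Psi(fe')+\Psi(v').$$
Hence $\Phi(e)+\Phi(e')=\Psi(v)+\Psi(v')$, which lies in $\partial C_1$ by statement 4. ∎
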